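\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Ac}{\mathcal{A}}

\title[Uniqueness of $p$-energies on carpets]{Dominions and the uniqueness of
$p$-energies on generalized Sierpi\'nski carpets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend to every exponent $1<p<\infty$ the theorem of Barlow, Bass, Kumagai
and Teplyaev on the uniqueness of the Dirichlet form of a generalized
Sierpi\'nski carpet. In any dimension, and in particular on the Menger sponge,
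there is at most one locally symmetric energy of the form
$\int\langle df,df\rangle^{p/2}$, up to a scalar factor. There is exactly one
as soon as the carpet carries a $p$-energy of any kind. Two nonproportional
energies would produce disjoint dominions, and these would make the set of
energies unbounded in Hilbert's projective metric, whereas we show that its
diameter is finite. We also bound the dimension of the cotangent spaces by a
spectral dimension. Uniqueness among all locally symmetric $p$-energies follows
for every carpet of Hausdorff dimension less than two.
\end{abstract}

\section{Introduction}

\subsection{Motivations}

On a fractal, the substitute for $\int|\nabla f|^p$ is an eigenvector of a
monotone homogeneous renormalization operator. Such eigenvectors are usually
obtained by extracting subsequences. A uniqueness theorem is therefore needed
before one can speak of \emph{the} $p$-Laplacian of the fractal.

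For finitely ramified fractals and $p=2$, uniqueness was studied by Metz
\cite{Me} and Sabot \cite{Sa}; see \cite{KS} for other exponents. Generalized
Sierpi\'nski carpets are infinitely ramified, so that the eigenproblem is
infinite-dimensional. Dirichlet forms on them were built in
\cite{BB89,KZ,BB99}. Barlow, Bass, Kumagai and Teplyaev \cite{BBKT} proved that,
in every dimension, the local symmetries of the carpet determine such a form up
to a scalar factor.

For $p\neq2$, self-similar energies were constructed by Kigami \cite{Ki} and
Shimizu \cite{Sh} when $p$ exceeds the conformal dimension. Murugan and Shimizu
\cite{MS} treated all exponents on the standard planar carpet and conjectured
uniqueness there. Yang \cite{Ya} recently proved their conjecture. The
construction has since been extended to all generalized carpets
\cite[Thm.~4.8]{PI}, which leaves the following problem.

\begin{problem}\label{pb}
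Extend the uniqueness theorem of \cite{BBKT} to all $p\in(1,\infty)$, on all
generalized Sierpi\'nski carpets.
\end{problem}

One hypothesis of \cite{BBKT} needs a translation: the energies considered there
are quadratic. Its counterpart for general $p$ is that the pointwise norm of the
differential comes from an inner product. This property, borrowed from Gigli's
infinitesimally Hilbertian spaces \cite{Gi}, distinguishes $\int|\nabla f|^p$
from $\int\sum_j|\partial_jf|^p$ on a cube.

\subsection{Description of the main results}

We solve Problem~\ref{pb} with this translation. Fix $p\in(1,\infty)$ and a
generalized Sierpi\'nski carpet $K=\bigcup_{i\in S}F_i(K)\subset[0,1]^d$ (see
Section~\ref{sec:setting}). Let $N=|S|$ and let $G$ be the symmetry group of the
cube. We denote by $\Cc$ the cone of functionals $E:C(K)\to[0,\infty]$ such that
\begin{itemize}
\item[(E1)] $E^{1/p}$ is a seminorm, with the value $\infty$ allowed, and is
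lower semicontinuous for uniform convergence;
\item[(E2)] $E(\varphi\circ f)\le E(f)$ for all $1$-Lipschitz maps
$\varphi:\R\to\R$;
\item[(E3)] $E(f\circ g)=E(f)$ for all $g\in G$.
\end{itemize}
The renormalization operator is $\Rc E(f)=\sum_{i\in S}E(f\circ F_i)$. A
\emph{$p$-energy} is a sequence $(E_n)_{n\ge0}$ in $\Cc$ such that
$E_n=\Rc E_{n+1}$ for all $n$, and such that $E_0$ is finite on a dense subset
of $C(K)$ and is not identically zero. Thus $E_n$ is the energy of a cell of
level $n$. We call the sequence \emph{self-similar} if $E_n=\rho^nE_0$ for some
$\rho>0$, in which case $E_0$ is an eigenvector of $\Rc$.

If $E_0(f)<\infty$, the \emph{energy measure} $\Gamma_f$ is the measure on
$\Sigma=S^{\mathbb N}$ that gives mass $E_k(f\circ F_w)$ to the cylinder $[w]$,
for $w\in S^k$ and $F_w=F_{w_1}\circ\dots\circ F_{w_k}$. The $p$-energy is
\emph{Hilbertian} if, for all $f,h$ of finite energy, the functions
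$|du|=(d\Gamma_u/d\lambda)^{1/p}$, where $\lambda=\Gamma_f+\Gamma_h$, satisfy
\[
|d(f+h)|^2+|d(f-h)|^2=2|df|^2+2|dh|^2\qquad\lambda\text{-a.e.}
\]
For $p=2$, this means exactly that the $E_n$ are quadratic forms.

\begin{theorem}[Uniqueness]\label{thm:main}
Any two Hilbertian $p$-energies on $K$ are proportional. If $K$ carries a
$p$-energy, then it carries a Hilbertian one, and the latter is self-similar.
\end{theorem}

No self-similarity, Poincar\'e inequality or uniform convexity is assumed. The
proof relies on the following estimate, which says that the set of $p$-energies
has finite diameter in Hilbert's projective metric.

\begin{theorem}\label{thm:bounded}
There is a constant $C=C(d,p)$ such that any two $p$-energies satisfy
$C^{-1}bE_n\le E'_n\le CbE_n$ for some $b>0$ and all $n$.
\end{theorem}

A bound of this kind is also central in \cite{BBKT}, where one form is then
subtracted from another. For general $p$ the subtraction may destroy convexity.
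Our last step parallels, and takes its terminology from, the mechanism found by
Akian, Gaubert and Hochart \cite{AGH} for
maps of the orthant. There, two eigenvectors give disjoint \emph{dominions},
namely the sets where their ratio is extremal. Moreover, slice spaces are
unbounded when there are disjoint dominions at infinity, which are detected by
sending the coordinates in a set of states to infinity. In our setting one
notion of dominion plays both roles, once sets of states are replaced by fields
of subspaces of a cotangent bundle $(T_\omega)_{\omega\in\Sigma}$. Boundedness
then implies uniqueness.

We next ask when the Hilbertian hypothesis holds automatically.

\begin{theorem}\label{thm:rank}
Suppose that $K$ carries a $p$-energy. Let $\rho$ be the factor given by
Theorem~\ref{thm:main} and set $d_s=p\log N/\log(\rho N)$. Then
$\dim T_\omega\le d_s\le\dim_{\mathrm H}K$ almost everywhere. If $d_s<2$, then
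any two $p$-energies on $K$, Hilbertian or not, are proportional.
\end{theorem}

This covers all planar carpets other than the full square, and all carpets of
Hausdorff dimension less than two in $\R^d$. It extends the theorem of \cite{Ya}
beyond the standard carpet and beyond self-similar energies. For $p=2$, the
dimension bound is due to Hino \cite{Hi13}; see also \cite{CM}. We do not decide
whether a carpet with $d_s\ge2$, other than the cube, can carry a $p$-energy
that is not Hilbertian.

Theorems~\ref{thm:bounded}, \ref{thm:main} and \ref{thm:rank} are proved in
Sections~\ref{sec:bounded}, \ref{sec:dominions} and \ref{sec:rank},
respectively. Section~\ref{sec:appl} contains applications.

\section{Symmetries and boundedness in Hilbert's metric}\label{sec:bounded}

In this section and the next, $C$ and $c$ are positive constants that depend
only on $d$ and $p$. We write $\mu(f)=\int f\,d\mu$.

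\subsection{The setting}\label{sec:setting}

Let $d\ge2$ and $l\ge3$ be integers, $Q=[0,1]^d$, $S\subset\{0,\dots,l-1\}^d$
and $F_i(x)=(x+i)/l$. Let $K$ be the attractor of $(F_i)_{i\in S}$ and
$\pi:\Sigma\to K$ the coding map. Functions on $K$ are also viewed on $\Sigma$,
through $\pi$. Put $Q_w=F_w(Q)$ and $K_w=F_w(K)$. For distinct words of the same
length, $v\sim w$ means that $Q_v$ and $Q_w$ share a facet. We use the following
properties of generalized Sierpi\'nski carpets, and we allow $K=Q$:
\begin{itemize}
\item the family $(Q_i)_{i\in S}$ is $G$-invariant and $K$ meets $\partial Q$;
\item the graph $(S^k,\sim)$ is connected;
\item for each $x$, the subgraph $\{w\in S^k\mid x\in Q_w\}$ is connected or
empty.
\end{itemize}
The last two are assumed for $k=1$. They follow for all $k$ by induction, since
the subdivisions of adjacent cubes are mirror images of each other. The group
$G$ acts on $S$, hence letterwise on words and on $\Sigma$, and
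$g\circ F_w=F_{gw}\circ g$. We denote by $\sigma_j\in G$ the reflection
$x_j\mapsto1-x_j$. The \emph{faces} of $K$ are the sets
$B_j^t=K\cap\{x_j=t\}$, $t\in\{0,1\}$.

Fix a $p$-energy and write $\|f\|_n=E_n(f)^{1/p}$ and $\F_n=\{E_n<\infty\}$. By
(E2), constants have zero energy and $\|u^2\|_n\le2\|u\|_\infty\|u\|_n$.
Polarization gives
\begin{equation}\label{eq:product}
\|uv\|_n\le(\|u\|_\infty+\|v\|_\infty)(\|u\|_n+\|v\|_n).
\end{equation}
Call a continuous function $\psi:K\to[0,1]$ \emph{admissible} if it equals $0$
on $B_1^0$ and $1$ on $B_1^1$. Let $\kappa_n$ be the infimum of $E_n$ over
admissible functions. The space $\F_n$ is dense, since it contains $f\circ F_w$
for $f\in\F_0$ and $w\in S^n$. By truncation, $\kappa_n<\infty$.

\begin{example}\label{ex:cube}
Let $K=Q$ and let $|\cdot|_*$ be a norm on $\R^d$ that is invariant under signed
permutations. Then $E_n(f)=l^{(p-d)n}\int_Q|\nabla f|_*^p$, with domain
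$W^{1,p}\cap C(Q)$, is a $p$-energy. It is Hilbertian only if $|\cdot|_*$ is a
multiple of the Euclidean norm. Here $d_s=d$, so the condition $d_s<2$ in
Theorem~\ref{thm:rank} cannot be relaxed to $d_s\le2$.
\end{example}

\subsection{Interpolation and discretization}

The next two lemmas adapt the gluing of potentials and of flows used by Barlow
and Bass \cite{BB90} to estimate resistances.

Let $\psi$ be admissible. We may average it over the group generated by
$\sigma_2,\dots,\sigma_d$ without increasing its energy, and we always do so.
Let $\psi_j$ be $\psi$ composed with the exchange of $x_1$ and $x_j$, and let
$\Psi=(\psi_1,\dots,\psi_d)$. The formula
\[
\Psi^{(k)}\circ F_w=F_w\circ\Psi,\qquad w\in S^k,
\]
defines a continuous map on $K$. Indeed, suppose that $F_w(x)=F_v(y)$. Then $y$
is obtained from $x$ by reflecting some coordinates that equal $0$ or $1$. Hence
$\Psi(y)-\Psi(x)=y-x$, and $F_w(\Psi(x))=F_v(\Psi(y))$.

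\begin{lemma}\label{lem:interp}
Given $\psi$ and numbers $(a_w)_{w\in S^k}$, there is $u\in C(K)$ such that each
$u\circ F_w$ is a multi-affine polynomial in $\Psi$, with values in the convex
hull of $\{a_v\mid Q_v\cap Q_w\ne\emptyset\}$, and
\[
E_n(u)\le CE_{n+k}(\psi)\sum_{v\sim w}|a_v-a_w|^p.
\]
Consequently, if $f\in C(K)$ and $a_w$ lies in the convex hull of $f(K_w)$ for
every word $w$, then
\begin{equation}\label{eq:upper}
E_n(f)\le C\liminf_{k\to\infty}\kappa_{n+k}\sum_{v\sim w\in S^k}|a_v-a_w|^p.
\end{equation}
\end{lemma}

\begin{proof}
Give each vertex of a cube of level $k$ the value $a_v$ of one of the cubes that
contain it. Extend these values to a function $A$ that is multi-affine on each
$Q_w$, and set $u=A\circ\Psi^{(k)}$. The coefficients of $A\circ F_w-a_w$ are at
most $C\max|a_v-a_w|$ in absolute value, the maximum being over the cubes that
meet $Q_w$. By \eqref{eq:product},
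$E_{n+k}(u\circ F_w)\le CE_{n+k}(\psi)\max|a_v-a_w|^p$. Two cubes with a common
vertex are joined by a path of cubes containing that vertex, so summing over $w$
gives the first bound. In the second statement the interpolants converge
uniformly to $f$, whichever $\psi$ is used at each level, and (E1) applies.
\end{proof}

In particular $\kappa_n>0$ for all large $n$, since otherwise $E_0$ would vanish
identically.

\begin{lemma}\label{lem:faces}
If $\kappa_n>0$, each face $B$ carries a probability measure $\mu^n_B$, with
$g_*\mu^n_B=\mu^n_{gB}$ for $g\in G$, such that
\[
|\mu_B^n(f)-\mu^n_{B'}(f)|\le2\kappa_n^{-1/p}\|f\|_n
\]
for all faces $B,B'$ and all $f$. For opposite faces the factor $2$ can be
omitted.
\end{lemma}

\begin{proof}
Truncation shows that $\min_{B_1^1}f-\max_{B_1^0}f\le\kappa_n^{-1/p}\|f\|_n$ for
$f\in\F_n$. The pairs of probability measures on these two faces form a compact
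convex set. By the minimax theorem, one such pair satisfies
$\mu_{B_1^1}(f)-\mu_{B_1^0}(f)\le\kappa_n^{-1/p}\|f\|_n$ for all $f\in\F_n$.
Replacing $f$ by $-f$, we bound the absolute value. Average this pair over the
symmetries that preserve $\{B_1^0,B_1^1\}$, and transport the result to the
other faces. This settles the case of opposite faces.

By symmetry it remains to compare $B_1^0$ and $B_2^0$. Let $g$ exchange $x_1$
and $x_2$, and put $h=f-f\circ g$ and $u=h\mathbf 1_{\{x_1\le x_2\}}$. The
function $h_\varepsilon=\operatorname{sign}(h)(|h|-\varepsilon)^+$ vanishes near
$\{x_1=x_2\}$. So on every small enough cell,
$h_\varepsilon\mathbf 1_{\{x_1\le x_2\}}$ coincides with $h_\varepsilon$ or with
$0$, and its energy is at most $E_n(h)$. By (E1),
$\|u\|_n\le\|h\|_n\le2\|f\|_n$. Since $u=h$ on $B_1^0$ and $u=0$ on $B_1^1$,
\[
|\mu_{B_1^0}(f)-\mu_{B_2^0}(f)|=|\mu_{B_1^0}(u)-\mu_{B_1^1}(u)|
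\le2\kappa_n^{-1/p}\|f\|_n.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:bounded}}

For large $n$, let $\mu^n$ be the average of the $2d$ measures $\mu_B^n$. By
Lemma~\ref{lem:faces},
\begin{equation}\label{eq:D}
D_n(f):=\kappa_n\sum_B|\mu_B^n(f)-\mu^n(f)|^p\le CE_n(f).
\end{equation}
If $v\sim w$, the measures that $K_v$ and $K_w$ induce on their common face
coincide. So the numbers $a_w=\mu^{n+k}(f\circ F_w)$, $w\in S^k$, satisfy
\[
\kappa_{n+k}|a_v-a_w|^p\le C\big(D_{n+k}(f\circ F_v)+D_{n+k}(f\circ F_w)\big).
\]
Let $(E_n')$ be a second $p$-energy, with constants $\kappa'_n$. Applying
\eqref{eq:upper} to it, we obtain
\begin{equation}\label{eq:compare}
E_n'(f)\le C\liminf_{k\to\infty}\frac{\kappa'_{n+k}}{\kappa_{n+k}}
\sum_{w\in S^k}D_{n+k}(f\circ F_w),
\end{equation}
where the sum is at most $CE_n(f)$.

Set $b=\liminf\kappa_k'/\kappa_k$ and $b'=\liminf\kappa_k/\kappa_k'$. If $b=0$,
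then $E_0'$ vanishes on the dense set $\F_0$, hence everywhere by (E1). Thus
$b>0$, and likewise $b'>0$. Both are therefore finite, and $b'\le1/b$. Now
\eqref{eq:compare} and its counterpart with the two energies exchanged give
$E_n'\le CbE_n$ and $E_n\le Cb^{-1}E_n'$. \qed

\medskip
The shifted sequence $(E_{n+1})$ is also a $p$-energy. Hence all terms of all
$p$-energies have the same domain $\F$, on which they define equivalent
seminorms, and all the $\kappa_n$ are positive. We write
$\|\cdot\|=\|\cdot\|_0$. If $\|f\|=0$, the numbers $a_w$ above do not depend on
$w\in S^k$, so $f$ is constant.

\begin{lemma}\label{lem:mazur}
The space $(\F,\|\cdot\|)$ is separable. Every equivalent seminorm on $\F$,
extended by $\infty$ to $C(K)$, is lower semicontinuous.
\end{lemma}

\begin{proof}
Take the limit of $(\sum_{w\in S^k}D_k(f\circ F_w))^{1/p}$ along a free
ultrafilter. This seminorm is equivalent to $\|\cdot\|$, by \eqref{eq:D} and by
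\eqref{eq:compare} with $E'=E$. It satisfies Clarkson's inequalities, being a
limit of $\ell^p$ norms of linear maps. So the completion of $\F/\R$ is
reflexive.

Let $f_k\to f$ uniformly, with $\|f_k\|$ bounded. Then $f\in\F$. By Mazur's
lemma there are convex combinations $h_j$ of $\{f_k\mid k\ge j\}$ that form a
Cauchy sequence for $\|\cdot\|$. They tend to $f$ uniformly, so
$\|h_j-f\|\le\liminf_i\|h_j-h_i\|\to0$. The second assertion follows by
convexity. For the first, choose a countable uniformly dense subset of each ball
$\{\|f\|\le j\}$ and take rational linear combinations.
\end{proof}

\section{Dominions and uniqueness of energies}\label{sec:dominions}

\subsection{The cotangent bundle}

The following construction is in the spirit of \cite{Ch,Hi10}. Let $V$ be a
countable dense $\mathbb Q$-subspace of $\F$ that is stable under composition
with the $F_i$ and with $G$. Define $\Gamma^n_f[w]=E_{n+|w|}(f\circ F_w)$, so
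that $\Gamma^0_f=\Gamma_f$. For a Borel set $A\subset\Sigma$, the map
$f\mapsto\Gamma^n_f(A)^{1/p}$ is a seminorm, and
\begin{equation}\label{eq:measures}
\Gamma_f^n(iA)=\Gamma^{n+1}_{f\circ F_i}(A),\qquad
\Gamma_f^n(gA)=\Gamma^n_{f\circ g}(A).
\end{equation}
Indeed, these facts hold for finite unions of cylinders.

Take a convergent positive combination of the $\Gamma_f$, $f\in V$. It dominates
$\Gamma_f$ for all $f\in\F$. Let $\nu$ be a convergent positive combination of
its images under the countable monoid generated by $G$, the shift and the maps
$\omega\mapsto i\omega$. Then for each $\gamma\in S\cup G$ there is a positive
function $J_\gamma$ with $\nu(\gamma A)=\int_AJ_\gamma\,d\nu$. In this section,
pointwise statements hold $\nu$-almost everywhere.

By martingale convergence,
$f\mapsto\lim_k(\Gamma_f[\omega_1\dots\omega_k]/\nu[\omega_1\dots\omega_k])^{1/p}$
is a seminorm on $V$. Let $T_\omega$ be the associated separated completion, a
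real Banach space with norm $|\cdot|_\omega$, and let $df(\omega)$ be the image
of $f$. For $f\in\F$, set $df=\lim df_j$, where $f_j\in V$ and
$\sum\|f_j-f\|<\infty$. Then $d$ is linear and $\Gamma_f=|df|^p\nu$.

By Theorem~\ref{thm:bounded}, the measures $\Gamma^n_f$ of any $p$-energy are
comparable to $\Gamma_f$. They therefore define norms $|\cdot|_{n,\omega}$ on
the same spaces $T_\omega$. By \eqref{eq:measures}, the rules
$L_i\,df(i\omega)=d(f\circ F_i)(\omega)$ and
$L_g\,df(g\omega)=d(f\circ g)(\omega)$ define linear maps
$L_\gamma:T_{\gamma\omega}\to T_\omega$ such that
\begin{equation}\label{eq:similar}
|L_i\xi|_{n+1,\omega}=J_i(\omega)^{1/p}|\xi|_{n,i\omega},\qquad
|L_g\xi|_{n,\omega}=J_g(\omega)^{1/p}|\xi|_{n,g\omega}.
\end{equation}
Neither the maps nor the factors depend on the $p$-energy. The maps are
bijective, because $f\mapsto f\circ g$ and $f\mapsto f\circ F_i$ send $\F$
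continuously onto $\F$. To see the latter, extend a function on $K_i$ to all
cells of level one by successive even reflections. A $p$-energy is Hilbertian if
and only if all its norms $|\cdot|_{n,\omega}$ come from inner products.

\begin{lemma}\label{lem:chain}
If $f\in\F^r$ and $\varphi\in C^1(\R^r)$, then $\varphi(f)\in\F$ and
$d\varphi(f)=\sum_j\partial_j\varphi(f)\,df_j$.
\end{lemma}

\begin{proof}
Let $r=1$ and $a\in\mathbb Q$. Applying (E2) on small cells to a multiple of
$t\mapsto\varphi(t)-at$ gives $|d\varphi(f)-a\,df|\le|\varphi'(f)-a||df|$. Now
let $a$ tend to $\varphi'(f(\omega))$. The Leibniz rule follows by polarization,
and with it the case of polynomials in $r$ variables. In general, let
polynomials $P_k$ tend to $\varphi$ in $C^1$ on a cube containing $f(K)$. Then
$P_k(f)$ is Cauchy in $\F$, and it converges to $\varphi(f)$ in $\F$ by (E1).
\end{proof}

The next proof ends with Grothendieck's argument on subspaces of $L^\infty$
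\cite{Gr}.

\begin{lemma}\label{lem:finite}
We have $\dim T_\omega\le C$.
\end{lemma}

\begin{proof}
Let $f\in\F^r$ be such that $df_1,\dots,df_r$ are independent on a set of
positive measure. Put $\lambda=\sum_j\Gamma_{f_j}$ and write
$\Gamma_{a\cdot f}=n_\omega(a)^p\lambda$, where $n_\omega\le|\cdot|_{\ell^1}$ is
a seminorm on $\R^r$. The space of norms on $\R^r$ is separable. So there is a
norm $n_*$ for which $A=\{\omega\mid n_*/2\le n_\omega\le2n_*\}$ has positive
$\lambda$-measure. Choose $M$ with $|\cdot|_{\ell^1}\le Mn_*$, and let
$\varepsilon>0$. In some cylinder, $A$ has relative measure at least
$1-\varepsilon$. After passing to that cell, shifting the $p$-energy and
rescaling, we may assume that $\lambda(\Sigma)=1$ and
$\lambda(A)\ge1-\varepsilon$.

Call $w\in S^k$ good if $\lambda([w]\setminus A)<M^{-p}\lambda[w]$. The other
cylinders of length $k$ have total mass at most $M^p\varepsilon$. By
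\eqref{eq:D}, they contribute at most $CM^{2p}\varepsilon\,n_*(a)^p$ to
$\sum_wD_k(a\cdot f\circ F_w)$. Also
$E_0(a\cdot f)\ge(1-\varepsilon)2^{-p}n_*(a)^p$. For small $\varepsilon$,
inequality \eqref{eq:compare} with $E'=E$ thus gives
\[
\liminf_{k\to\infty}\sum_{w\text{ good}}D_k(a\cdot f\circ F_w)\ge c\,n_*(a)^p,
\qquad a\in\R^r.
\]
For good $w$ we have $\Gamma_{a\cdot f}[w]\le(2^p+1)n_*(a)^p\lambda[w]$. Hence
$D_k(a\cdot f\circ F_w)=\lambda[w]\sum_B|a\cdot y_{w,B}|^p$, with vectors
$y_{w,B}$ in the compact set
$Y=\{y\mid|a\cdot y|\le Cn_*(a)\text{ for all }a\}$.

Complete $\frac1{2d}\sum_{w\text{ good}}\sum_B\lambda[w]\delta_{y_{w,B}}$ to a
probability measure by a mass at $0$, and let $\theta$ be a weak limit point as
$k\to\infty$. The functions $\phi(y)=a\cdot y$ form an $r$-dimensional subspace
of $L^p(\theta)$ on which $\sup_Y|\phi|\le C\|\phi\|_{L^p(\theta)}$. By
H\"older's inequality, $\sup_Y|\phi|\le C\|\phi\|_{L^2(\theta)}$ as well. An
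orthonormal basis of this subspace then satisfies $\sum_j\phi_j(y)^2\le C^2$ on
$Y$. Integrating, we get $r\le C^2$.
\end{proof}

So $\Sigma$ splits into countably many Borel sets, on each of which finitely
many fixed differentials form a basis of $T_\omega$. Measurability of fields of
norms or subspaces refers to these bases.

\begin{lemma}\label{lem:renorm}
Let $|\cdot|'_{n,\omega}$ be measurable fields of norms satisfying
\eqref{eq:similar}, each equivalent to $|\cdot|_\omega$ uniformly in $\omega$.
Set $E_n'(f)=\int(|df|'_{n,\omega})^p\,d\nu$ on $\F$, and $E'_n=\infty$
elsewhere. Then $(E_n')$ is a $p$-energy, whose norms are the given ones.
\end{lemma}

\begin{proof}
Property (E1) is Lemma~\ref{lem:mazur}. Property (E2) follows from
Lemma~\ref{lem:chain} when $\varphi$ is $C^1$, and then from (E1) by
mollification. A continuous $f$ belongs to $\F$ if and only if all the
$f\circ F_i$ do. Finally, \eqref{eq:similar} yields (E3) and
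$E'_{n+|w|}(f\circ F_w)=\int_{[w]}(|df|'_{n,\omega})^p\,d\nu$, which gives the
remaining claims.
\end{proof}

\begin{corollary}\label{cor:john}
If $K$ carries a $p$-energy, it carries a Hilbertian one.
\end{corollary}

\begin{proof}
Replace the unit ball of each norm $|\cdot|_{n,\omega}$ by its John ellipsoid.
This operation is continuous and commutes with linear isomorphisms, so it
preserves measurability and \eqref{eq:similar}. It changes the norm by a factor
of at most $\sqrt{\dim T_\omega}$. Apply Lemmas~\ref{lem:finite}
and~\ref{lem:renorm}.
\end{proof}

\subsection{Dominion condition}

Consider a game whose positions are the triples $(n,\omega,\xi)$ with
$\xi\in T_\omega$. A move consists in entering a cell through $L_i$, leaving one
through $L_i^{-1}$, or applying a symmetry $L_g$. We call \emph{dominion} a
family of subspaces that the moves cannot leave. Precisely, it is a measurable
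family of subspaces $\Delta_{n,\omega}\subset T_\omega$, not all zero almost
everywhere, such that
\begin{equation}\label{eq:dominion}
L_i\Delta_{n,i\omega}=\Delta_{n+1,\omega},\qquad
L_g\Delta_{n,g\omega}=\Delta_{n,\omega}.
\end{equation}

\begin{theorem}\label{thm:dominion}
Every dominion satisfies $\Delta_{n,\omega}=T_\omega$ for all $n$ and almost all
$\omega$. In particular, no two dominions are disjoint, in the sense of meeting
only at zero.
\end{theorem}

\begin{example}
On the square, the lines spanned by $dx_1$ and by $dx_2$ are preserved by all
moves except the symmetries that exchange the axes. Without these symmetries
they would be disjoint dominions, and the energies
$\int(t^2|\partial_1f|^2+|\partial_2f|^2)^{p/2}$ would escape to infinity in
Hilbert's metric.
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:dominion}]
Take a Hilbertian $p$-energy, and let $P$ be the orthogonal projection onto
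$\Delta_{n,\omega}$ for its norm $|\cdot|_{n,\omega}$. The moves are
similarities, so they commute with $P$ by \eqref{eq:dominion}. For $t>1$, the
norms
\[
|\xi|'_{n,\omega}=\big(t^2|P\xi|_{n,\omega}^2+|\xi-P\xi|_{n,\omega}^2\big)^{1/2}
\]
therefore define a $p$-energy, by Lemma~\ref{lem:renorm}. Apply
Theorem~\ref{thm:bounded} on every cylinder and differentiate. This gives $b>0$
such that $b/C\le(|\xi|'_{n,\omega}/|\xi|_{n,\omega})^p\le Cb$ for all $n$,
almost all $\omega$ and all $\xi\ne0$. Taking $\xi$ in the dominion, we get
$t^p\le Cb$. If its orthogonal complement were nonzero on a set of positive
measure, we would also get $b\le C$. This is impossible for large $t$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $(E_n)$ and $(E_n')$ be Hilbertian. Write
$\langle\xi,\zeta\rangle'_{n,\omega}=\langle A_{n,\omega}\xi,\zeta\rangle_{n,\omega}$
with $A_{n,\omega}$ self-adjoint. By Theorem~\ref{thm:bounded}, all eigenvalues
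lie in a fixed compact subset of $(0,\infty)$. The moves are similarities with
the same ratios for both energies, so they intertwine the operators
$A_{n,\omega}$. For $s>0$, the sums of the eigenspaces with eigenvalue at most
$s$ thus satisfy \eqref{eq:dominion}. So do the sums of the other eigenspaces.
By Theorem~\ref{thm:dominion}, one of these two families is zero. As this holds
for all rational $s$, there is a constant $s_0$ with
$A_{n,\omega}=s_0\,\mathrm{Id}$. Hence $E_n'=s_0^{p/2}E_n$ for all $n$.

Existence is Corollary~\ref{cor:john}. If $(E_n)$ is Hilbertian, so is
$(E_{n+1})$, and uniqueness gives $E_{n+1}=\rho E_n$. \qed

\section{Dimension of the cotangent spaces}\label{sec:rank}

Let $E_n=\rho^nE$ be the Hilbertian $p$-energy, normalized by $\kappa_0=1$. Let
$\mu_B=\mu_B^0$, let $m$ be the uniform self-similar probability measure on $K$,
and let $p'=p/(p-1)$. We denote by $L^p(T)$ the space of $p$-integrable sections
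for $\nu$. Energy measures are now pushed forward to $K$ without a change of
notation, and constants may depend on $K$.

\subsection{A Sobolev inequality}

Poincar\'e inequalities on carpets are established in \cite{MS,PI}. We derive
the version we need directly from the axioms.

\begin{lemma}\label{lem:sobolev}
We have $\rho N\ge l^p$. If $q\in[p,\infty]$ and $\rho N^{p/q}>1$, then
$\|f-m(f)\|_{L^q(m)}\le C_q\|f\|$ for $f\in\F$. Moreover, for $v\sim w$ in $S^k$,
\begin{equation}\label{eq:sobolev}
\inf_{a\in\R}\big(\|f\circ F_v-a\|_{L^q(m)}+\|f\circ F_w-a\|_{L^q(m)}\big)
\le C_q\big(\rho^{-k}\Gamma_f(K_v\cup K_w)\big)^{1/p}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi^j$ be a minimizing sequence for $\kappa_0$. By uniform convexity,
$d\psi^j$ converges in $L^p(T)$ to a section $\xi$ of norm one. Put
$\eta=|\xi|^{p-2}\xi$, and let $\alpha$ be the probability measure
$\pi_*(|\xi|^p\nu)$. For $u\in\F$ and $t\in\R$, Lemma~\ref{lem:faces} applied to
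$\psi^j+tu$ gives $1+t(\mu_{B_1^1}-\mu_{B_1^0})(u)\le\|\xi+t\,du\|_{L^p(T)}$.
Differentiating at $t=0$, we find
$(\mu_{B_1^1}-\mu_{B_1^0})(u)=\int\langle\eta,du\rangle\,d\nu$. For $u=h\psi$,
with $h,\psi\in\F$ and $\psi$ admissible, this yields
\begin{equation}\label{eq:flux}
\Big|\mu_{B_1^1}(h)-\int h\langle\eta,d\psi\rangle\,d\nu\Big|
\le\int|\eta||dh|\,d\nu.
\end{equation}
Letting $\psi=\psi^j$ and $j\to\infty$, we get
\begin{equation}\label{eq:alpha}
|\mu_{B_1^1}(h)-\alpha(h)|\le\int|\eta||dh|\,d\nu\le\|h\|.
\end{equation}
Combine \eqref{eq:flux} and \eqref{eq:alpha} for $h=|f|^p$ and use H\"older's
inequality. The result is
\[
\|f\|_{L^p(\alpha)}\le2p\|f\|+\|f\|_{L^p(\Gamma_\psi)}.
\]
Now take for $\psi$ the first coordinate of the map $\Psi^{(1)}$ built from
$\psi^j$, so that $\psi\circ F_i-\psi^j/l$ is constant. As $j\to\infty$,
\begin{equation}\label{eq:recursion}
\|f\|_{L^p(\alpha)}\le2p\|f\|
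+\frac1l\Big(\rho\sum_{i\in S}\|f\circ F_i\|_{L^p(\alpha)}^p\Big)^{1/p}.
\end{equation}
For $f=1$ this reads $\rho N\ge l^p$.

By \eqref{eq:alpha}, Lemma~\ref{lem:faces} and the connectedness of $(S,\sim)$,
the numbers $\alpha(f\circ F_i)$ differ by at most $C\|f\|$. Let $a$ be one of
them and set $W(f)=\|f-\alpha(f)\|_{L^p(\alpha)}$. Then \eqref{eq:recursion}
gives
\begin{equation}\label{eq:W}
\tfrac12W(f)\le\|f-a\|_{L^p(\alpha)}
\le C\|f\|+\frac1l\Big(\rho\sum_{i\in S}W(f\circ F_i)^p\Big)^{1/p}.
\end{equation}
Fix an admissible $\psi$ with $E(\psi)\le2$. Let $\Ac_k$ be the space of
continuous $u$ such that $u\circ F_w$ is a multi-affine polynomial in $\Psi$ for
all $w\in S^k$. Let $P_k$ be the best constant in $W\le P_k\|\cdot\|$ on
$\Ac_k$. We have $P_0<\infty$, since $\Ac_0$ is finite-dimensional and only
constants have zero energy. By \eqref{eq:W}, $P_k\le2C+(2/l)P_{k-1}$. As
$l\ge3$, the $P_k$ are bounded. By Section~\ref{sec:bounded}, each $f\in\F$ is a
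uniform limit of functions $u_k\in\Ac_k$ with $\|u_k\|\le C\|f\|$. Hence
$W\le C\|\cdot\|$ on $\F$.

Inequality \eqref{eq:W} now gives $|\alpha(f)-\alpha(f\circ F_i)|\le C\|f\|$.
Telescoping,
\[
|f(\pi\omega)-\alpha(f)|\le C\sum_{k\ge0}\|f\circ F_{\omega_1\dots\omega_k}\|.
\]
For the uniform product measure on $\Sigma$, the $k$th term has $L^q$ norm at
most $N^{-k/q}\rho^{-k/p}\|f\|$. These bounds are summable, which proves the
inequality on $K$. Together with \eqref{eq:alpha} and Lemma~\ref{lem:faces},
they also give \eqref{eq:sobolev}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rank}}

Since $\rho N\ge l^p$, we have $d_s\le\log N/\log l=\dim_{\mathrm H}K$. Every
norm on a line is Euclidean, so the last assertion follows from the dimension
bound and Theorem~\ref{thm:main}.

Suppose then that $f\in\F^r$ has independent differentials on a set of positive
measure, and that $r>d_s$, that is,
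\begin{equation}\label{eq:hyp}
\rho N^{1-p/r}>1.
\end{equation}
Put $\lambda=\sum_j\Gamma_{f_j}$. Constants may now depend on $f$. We follow the
blow-up strategy of Hino \cite{Hi13}. Harmonic functions are replaced by flows,
which play the role of the normal currents in \cite{EM}.

\subsubsection*{Step 1: independent flows}
Call \emph{flow} a section $\eta$ in the unit ball of $L^{p'}(T)$ for which
there is a finite signed measure $\tau$ on $K$ with
$\int\langle\eta,du\rangle\,d\nu=\tau(u)$ for all $u\in\F$. By (E1), $\|\cdot\|$
is the supremum of the continuous linear forms on $C(K)$ that it dominates. By
the Hahn--Banach theorem in $L^p(T)$, each of these comes from a flow. So there
is a countable family of flows with
$\|a\cdot f\|=\sup_\eta\int\langle\eta,a\cdot df\rangle\,d\nu$ for all
$a\in\R^r$. Let $M_\eta(x)\in\R^r$ be the density of
$\pi_*(\langle\eta,df\rangle\nu)$ with respect to $\lambda$.

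We claim that the $M_\eta(x)$ span $\R^r$ on a set of positive
$\lambda$-measure. Otherwise there is a measurable unit vector $n(x)$ orthogonal
to all of them. For $a\in\R^r$ and a Borel set $A\subset K$, replacing $a$ by
$a-\mathbf 1_An$ does not change $\int\langle\eta,a\cdot df\rangle\,d\nu$. Hence
\[
\int_{\pi^{-1}A}|a\cdot df|^p\,d\nu\le\int_{\pi^{-1}A}|(a-n)\cdot df|^p\,d\nu.
\]
Partition $K$ into sets on which $n$ is within $\varepsilon$ of a constant $a$.
Summing gives $\int|n\cdot df|^p\,d\nu\le C\varepsilon^p$. So $n\cdot df=0$
almost everywhere, contrary to the choice of $f$.

Choose flows $\eta_1,\dots,\eta_r$ whose vectors are independent on a set of
positive measure, with associated measures $\tau_i$, and put
\[
\Lambda=\lambda+\sum_i\big(\pi_*(|\eta_i|^{p'}\nu)+|\tau_i|\big).
\]
Let $M$ be the matrix of the densities of
$\pi_*(\langle\eta_i,df_j\rangle\nu)$ with respect to $\Lambda$. Its entries are
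bounded by $1$. By Lusin's theorem, there is a compact set $Z$ with
$\lambda(Z)>0$ such that $M|_Z$ is continuous and invertible.

\subsubsection*{Step 2: choice of cells}
For an edge $e=\{v,w\}$ of $(S^k,\sim)$, set
\[
\delta_e=|m(f\circ F_v)-m(f\circ F_w)|,\qquad\gamma_e=\rho^k\delta_e^p.
\]
Let $U_e$ be the set of points of $K$ at sup-distance at most $2l^{-k}$ from
$Q_v\cup Q_w$. At each level these sets have bounded overlap. Let $O_j$ be the
open $1/j$-neighborhood of $Z$, and put
$\varepsilon_j=\Lambda(O_j\setminus Z)+1/j$, which tends to $0$.

Apply \eqref{eq:upper} in each cell of a fixed, sufficiently deep level that
meets $Z$. This shows that $\sum_{U_e\subset O_j}\gamma_e\ge c\lambda(Z)$ for
all large $k$, with $c$ independent of $j$. Over the same edges, the sum of
$\Lambda(U_e)+\Lambda(U_e\setminus Z)/\varepsilon_j$ is at most $C$. So there is
an edge $e_j=\{v,w\}$, of level $k\ge j$, such that, dropping indices,
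\begin{equation}\label{eq:select}
U\subset O_j,\qquad\gamma>0,\qquad\Lambda(U)\le C\gamma,\qquad
\Lambda(U\setminus Z)\le C\varepsilon_j\gamma.
\end{equation}
Along a subsequence, the sets $U$ converge to a point $x_*\in Z$. Also
$\delta\to0$, since $f$ is continuous.

\subsubsection*{Step 3: a limit density}
Apply Lemma~\ref{lem:interp} with the value $1$ on the cubes that meet
$Q_v\cup Q_w$ and $0$ on the others. We get $\chi:K\to[0,1]$, equal to $1$ on
$K_v\cup K_w$ and to $0$ off $U$, with $E(\chi)\le C\rho^k$. Set
\[
h=\frac{f-m(f\circ F_w)}{\delta},\qquad
\theta_j=\frac{h_*(\chi^p\Lambda)}{\gamma},\qquad
\zeta_j=\frac{h_*\Gamma_\chi}{\rho^k}.
\]
These measures on $\R^r$ have bounded masses. We may assume that they converge
vaguely to $\theta$ and $\zeta$. For $\varphi\in C_c^1(\R^r)$,
Lemma~\ref{lem:chain} gives
\[
\tau_i\big(\delta\chi^p\varphi(h)\big)
=\int\chi^p\big(M\nabla\varphi(h)\big)_i\,d\Lambda
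+p\delta\int\chi^{p-1}\varphi(h)\langle\eta_i,d\chi\rangle\,d\nu.
\]
By \eqref{eq:select}, the left-hand side is $o(\gamma)$, and replacing $M$ by
$M(x_*)$ causes an error $o(\gamma)$. By H\"older's inequality, the last term is
at most $p\gamma\,\zeta_j(|\varphi|)^{1/p}\theta_j(|\varphi|)^{1/p'}$ in
absolute value. Since $M(x_*)$ is invertible, we obtain
\[
|\theta(\nabla\varphi)|\le C\,\zeta(|\varphi|)^{1/p}\,\theta(|\varphi|)^{1/p'}.
\]
Thus the distributional gradient of $\theta$ is a finite measure, so $\theta$
has a density $z\in L^1(\R^r)$. By Young's inequality,
$|\nabla\theta|\le C(t^p\zeta+t^{-p'}\theta)$ as measures, for all $t>0$.
Letting $t\to0$ on null sets shows that $z\in W^{1,1}$. Optimizing in $t$ then
gives $|\nabla z|\le C\zeta_{\mathrm{ac}}^{1/p}z^{1/p'}$, where
$\zeta_{\mathrm{ac}}$ is the density of the absolutely continuous part of
$\zeta$. Therefore $z^{1/p}\in W^{1,p}(\R^r)$.

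\subsubsection*{Step 4: the case $p\ge r$}
Here \eqref{eq:hyp} gives $\rho>1$, so Lemma~\ref{lem:sobolev} applies with
$q=\infty$. By \eqref{eq:sobolev} and \eqref{eq:select}, the sets
$h(K_v\cup K_w)$ are uniformly bounded, and their $\theta_j$-measure is at least
$\lambda(K_v\cup K_w)/\gamma\ge c$. Fix $n$ and apply the lemma in the subcells
of depth $n$. It shows that $h(K_v\cup K_w)$ is covered by $2N^n$ balls, centered
in this set, whose radii satisfy $\sum t_i^p\le C\rho^{-n}$. By H\"older's
inequality,
\[
\sum t_i^r\le C\big(\rho N^{1-p/r}\big)^{-nr/p}.
\]
Along a subsequence in $j$ the centers and radii converge. So $\theta$ gives
mass at least $c$ to a union of closed balls obeying the same bound. Its volume
tends to $0$ as $n\to\infty$, by \eqref{eq:hyp}. This contradicts $z\in L^1$.

\subsubsection*{Step 5: the case $p<r$}
Let $s=r/(r-p)$. The Sobolev embedding in $\R^r$ gives $z\in L^s$. By
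\eqref{eq:hyp}, Lemma~\ref{lem:sobolev} applies with some finite $q>ps$. Let
$\beta_j$ be the average of $(h\circ F_v)_*m$ and $(h\circ F_w)_*m$. Inequality
\eqref{eq:sobolev} for $\varphi(h)$ gives
\begin{equation}\label{eq:limit}
\inf_{a\in\R}\|\varphi-a\|_{L^q(\beta_j)}\le C\,\theta_j(|\nabla\varphi|^p)^{1/p},
\qquad\varphi\in C^1(\R^r).
\end{equation}
Take $\varphi$ linear and recall that $m(h\circ F_w)=0$. We see that the
$\beta_j$ have bounded moments of order $q$. A subsequence thus converges to a
probability measure $\beta$. It is not a Dirac mass, because the two halves of
$\beta_j$ have barycenters at distance $1$. For compactly supported $\varphi$,
\eqref{eq:limit} passes to the limit.

Tile $\R^r$ by cubes $P$ of side $t$, and let $2P$ be the concentric double of
$P$. There is $c>0$ such that $\beta(2P)\le1-c$ for all $P$ once $t$ is small.
Take $\varphi$ equal to $1$ on $P$, supported in $2P$, with
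$|\nabla\varphi|\le C/t$. Then
\[
\beta(P)^{p/q}\le Ct^{-p}\int_{2P}z\le C\Big(\int_{2P}z^s\Big)^{1/s}.
\]
Summing over $P$, we get
\[
1\le C\,\|z\|_{L^s}^s\,\sup_P\Big(\int_{2P}z^s\Big)^{\frac q{ps}-1}.
\]
The right-hand side tends to $0$ with $t$, a contradiction. \qed

\section{Applications}\label{sec:appl}

\subsection{Canonical $p$-Laplacians}

Our axioms are weaker than the usual properties of self-similar energies. For
instance, \cite[Thm.~1.1]{MS} provides on the standard carpet a reflexive Banach
space $\F_p\subset L^p(m)$, such that $\F_p\cap C(K)$ is dense in $C(K)$, and a
functional $\mathcal E_p$ with the following properties. Its $p$th root is a
seminorm, and $\|\cdot\|_{L^p}+\mathcal E_p^{1/p}$ is an equivalent norm on
$\F_p$. It satisfies (E2), (E3) and $\mathcal E_p=\rho\,\Rc\mathcal E_p$. A
continuous $f$ lies in $\F_p$ if and only if all the $f\circ F_i$ do.
Reflexivity gives the lower semicontinuity in (E1). So on any carpet, a
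functional with these properties defines a $p$-energy on continuous functions.
Constructions on other carpets are given in \cite{Ki,Sh,PI}; our proofs do not
use them.

Whichever $p$-energy one starts from, the ellipsoids of
Corollary~\ref{cor:john} and the normalization $\kappa_0=1$ lead to the same
functional $E$. It is differentiable on $\F$, and
\[
-\langle\Delta_pf,u\rangle:=\int|df|^{p-2}\langle df,du\rangle\,d\nu
\]
defines a $p$-Laplacian that depends only on the carpet and on $p$.

\begin{example}
For the Menger sponge, $d=l=3$ and $N=20$. Theorem~\ref{thm:main} gives
uniqueness of the Hilbertian $p$-energy for every $p$, and
Theorem~\ref{thm:rank} gives $\dim T_\omega\le2$. The middle layer consists of
four disjoint cells. Place a copy of an admissible function on each of them, and
the constants $0$ and $1$ on the outer layers. This shows that $\rho\ge1/4$, so
$d_s\le p\log20/\log5$. Hence all $p$-energies on the sponge are proportional
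when $1<p<2\log5/\log20$.
\end{example}

\subsection{The power method}

\begin{corollary}
Suppose that $d_s<2$, and let $\Phi\in\Cc$ satisfy $a^{-1}E\le\Phi\le aE$ for
some $a\ge1$. Then $\Rc^k\Phi(f)/\Rc^k\Phi(h)\to E(f)/E(h)$ for all $f,h\in\F$
with $h$ nonconstant.
\end{corollary}

\begin{proof}
Let $E_n'$ be the pointwise limit of $\rho^k\Rc^{k-n}\Phi$ along a free
ultrafilter in $k$. It lies between $a^{-1}\rho^nE$ and $a\rho^nE$, so it is
lower semicontinuous by Lemma~\ref{lem:mazur}. The other axioms pass to the
limit. By Theorem~\ref{thm:rank}, $E_0'$ is a positive multiple of $E$. The
ratio thus has the same limit along every free ultrafilter.
\end{proof}

\section{Concluding remarks}

Two questions are left open. The first is whether every $p$-energy is Hilbertian
on every carpet other than the cube. By Theorem~\ref{thm:main}, this is
equivalent to uniqueness among all $p$-energies, and we have proved it only when
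$d_s<2$. The second is whether the rescaled graph energies converge for
$p\neq2$ without extracting a subsequence. Our result on the power method does
not cover them, since a graph energy is at infinite distance from $E$ in
Hilbert's projective metric.

\end{document}
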